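\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,enumerate,hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\pp}{\mathbb P}
\newcommand{\rr}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\bb}{\mathbb B}
\newcommand{\LL}{\mathbb L}
\newcommand{\ee}{\mathbf e}
\newcommand{\qq}{\mathsf q}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ep}{\hfill\ensuremath{\Box}}
\numberwithin{equation}{section}

\title[Multilevel Dyson Brownian motions]{Multilevel beta-Dyson Brownian motions for all positive beta}
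\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct the multilevel Dyson Brownian motion for every $\beta>0$ and every starting point in the closed Gelfand-Tseitlin cone, as the pathwise unique strong solution of a singular stochastic system. It couples $\beta$-Dyson Brownian motions of all dimensions so as to realize their intertwinings, and for $\beta<2$ it is not a semimartingale. This confirms a conjecture of Ramanan and Shkolnikov. We also show that it is the diffusive limit of the Jack chains of Gorin and Shkolnikov for all $\beta>0$. The proofs rest on writing the generator in divergence form with a bounded non-symmetric coefficient matrix.
\end{abstract}

\maketitle

\section{Introduction}

Let $\beta>0$ and $\theta:=\beta/2$. The $k$-dimensional $\beta$-Dyson Brownian motion is the unique strong solution (see \cite{CL}) of
\begin{equation}\label{DBM}
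\dd X_i(t)=\theta\sum_{j\ne i}\frac{\dd t}{X_i(t)-X_j(t)}+\dd B_i(t),\quad i=1,2,\ldots,k,
\end{equation}
in $\mathcal W^{(k)}:=\{x_1\le\cdots\le x_k\}$. We denote its semigroup by $P^{(k)}(t)$, $t\ge0$. For $x\in\mathcal W^{(k)}$, let $L^{(k-1)}(x,\cdot)$ be the law of the ordered roots of $\sum_iw_i\prod_{l\ne i}(z-x_l)$, where $w$ has the Dirichlet distribution with all $k$ parameters equal to $\theta$. This kernel is weakly continuous in $x$. When the $x_i$ are distinct, it has the Dixon-Anderson density
\begin{equation}\label{DA}
\Lambda(x,y):=\frac{\Gamma(k\theta)}{\Gamma(\theta)^k}\,\Delta(x)^{1-2\theta}\,\Delta(y)\prod_{i,j}|x_i-y_j|^{\theta-1}
\end{equation}
on $\{x_1<y_1<x_2<\cdots<y_{k-1}<x_k\}$, where $\Delta(x):=\prod_{i<j}(x_j-x_i)$. Ramanan and Shkolnikov \cite[Theorem 1.1]{RS} proved for all $\beta>0$ that
\begin{equation}\label{RSint}
L^{(k)}P^{(k)}(t)=P^{(k+1)}(t)L^{(k)},\quad t\ge0.
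\end{equation}
Analogues for Laguerre and Jacobi processes were later obtained in \cite{As}, \cite{KS}.

\medskip

The relations \eqref{RSint} only compare laws. Guided by the theory in \cite{BPS}, the authors of \cite{RS} conjectured in their Remark 1.3 that these relations are realized by one diffusion on the Gelfand-Tseitlin cone
\[
\G:=\big\{(x^{(k)}_i)_{1\le i\le k\le N}\in\rr^d:\ x^{(k)}_i\le x^{(k-1)}_i\le x^{(k)}_{i+1}\big\},\quad d:=N(N+1)/2,
\]
with the generator \eqref{gen} below and reflecting boundary conditions. They also predicted that this diffusion is not a semimartingale when $\beta<2$.

\medskip

For $\beta=2$ such a diffusion is the reflected Brownian motion of Warren \cite{Wa}. For $\beta>2$, Gorin and Shkolnikov \cite{GS} proved weak existence and uniqueness for the associated stochastic differential equation started in the interior of $\G$. They also introduced Markov chains based on Jack polynomials, proved their tightness under diffusive scaling for all $\beta>0$, and identified the limit with the solution of that equation for $\beta\ge4$. The closest work to ours is that of Budway and Shkolnikov \cite{BS}. For all $\beta>2$ and Gibbs initial laws they constructed a weak solution whose levels are Dyson Brownian motions, proved its uniqueness among the solutions with the prescribed fixed time distributions, and studied the limit $\beta\downarrow2$. For $\beta<2$, to our knowledge, only the subsequential limits of \cite{GS} were available, with no description of their dynamics. In this article we treat all $\beta>0$ and all starting points.

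\medskip

The statement requires some notation. We call an index $a=(k,i)$ a \emph{particle} on level $k$ and write $x_a=x_i^{(k)}$. Its left and right \emph{parents} are $(k-1,i-1)$ and $(k-1,i)$, whenever these exist. An \emph{edge} is a pair $e=(c,a)$ with $c$ a parent of $a$, and its \emph{gap} is $g_e(x):=|x_a-x_c|$. Let $\delta_a(x)$ be the distance from $x_a$ to the nearest parent, with $\delta_{(1,1)}:=\infty$. Set
\begin{equation}\label{gen}
\A:=\frac12\sum_a\partial_a^2+\sum_ab_a\partial_a,\qquad
b_{(k,i)}(x):=\sum_{j=1}^{k-1}\frac{\theta-1}{x^{(k)}_i-x^{(k-1)}_j}-\sum_{j\ne i}\frac{\theta-1}{x^{(k)}_i-x^{(k)}_j}.
\end{equation}
By interlacing, every denominator in $b_a$ is at least $\delta_a$ in absolute value.

\begin{definition}\label{def}
A \emph{solution} is a continuous adapted $\G$-valued process $X$, together with a standard $d$-dimensional Brownian motion $B$ in the same filtration, such that almost surely:
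\begin{enumerate}[(i)]
\item $\{t:X(t)\in\partial\G\}$ has Lebesgue measure zero;
\item for every particle $a$ and every interval $[s,t]$ on which $\delta_a(X)>0$,
\begin{equation}\label{SDE}
X_a(t)-X_a(s)=\int_s^tb_a(X(u))\,\dd u+B_a(t)-B_a(s).
\end{equation}
\end{enumerate}
\end{definition}

No local times or principal values enter this definition. The boundary conditions of \cite{Wa} correspond to the test functions
\[
\D:=\{f\in C_c^\infty(\rr^d):\ \partial_af(x)=0\text{ whenever }x\in\G\text{ and }\delta_a(x)=0\}.
\]
For $y\in\mathcal W^{(N)}$, let $\LL(y,\cdot)$ be the law on $\G$ obtained by putting $y$ on level $N$ and sampling the other levels successively from $L^{(N-1)},\ldots,L^{(1)}$. Mixtures of these laws are called \emph{Gibbs}. Finally, on the interior $\G^\circ$ we define
\begin{equation}\label{rho}
\rho(x):=\Delta(x^{(N)})^{2\theta}\prod_{k=2}^N\Lambda(x^{(k)},x^{(k-1)}),\qquad \mu(\dd x):=\rho(x)\,\dd x,
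\end{equation}
and we let $\vol(x,r)$ be the $\mu$-measure of the ball $\bb(x,r)$ in $\G$. Our main result is the following.

\begin{theorem}\label{main}
Let $\beta>0$ and $N\ge1$.
\begin{enumerate}[(a)]
\item From every $x\in\G$ there is a solution. It is unique in law, pathwise unique, and adapted to the completed filtration of $B$.
\item Its law is the only law of a continuous $\G$-valued process started at $x$ that satisfies (i) and makes $f(X(t))-\int_0^t\A f(X(u))\,\dd u$ a martingale for all $f\in\D$. The solutions form a Feller process, whose semigroup $T(t)$ has a continuous density $\mathfrak p_t$ with respect to $\mu$. With $C=C(N,\beta)$,
\begin{equation}\label{gauss}
\frac{e^{-C|x-y|^2/t}}{C\vol(x,\sqrt t)}\le\mathfrak p_t(x,y)\le\frac{Ce^{-|x-y|^2/(Ct)}}{\vol(x,\sqrt t)},\quad x,y\in\G,\ t>0.
\end{equation}
\item For all $t\ge0$,
\begin{equation}\label{int}
\LL\,T(t)=P^{(N)}(t)\,\LL.
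\end{equation}
If the law of $X(0)$ is Gibbs, then so is the law of each $X(t)$, and each level $X^{(k)}$ is a $k$-dimensional $\beta$-Dyson Brownian motion.
\item If $\beta>2$, then \eqref{SDE} holds on all intervals, with an absolutely convergent integral. If $\beta<2$, then no coordinate other than $X^{(1)}_1$ is a semimartingale on any time interval of positive length.
\end{enumerate}
\end{theorem}

\begin{rmk}
The first $k$ levels of a solution form a solution with $k$ in place of $N$. Hence, projecting \eqref{int} onto level $N-1$ gives \eqref{RSint}, which we do not use in the proof. Started from $0$, the process has the Hermite $\beta$ corners process as its fixed time law. Since $b$ is homogeneous of degree $-1$, the map $X\mapsto e^{-t/2}X(e^t-1)$ produces the corresponding coupling of $\beta$-Dyson Ornstein-Uhlenbeck processes.
\end{rmk}

Our second result concerns the following Markov chain $Y$ on $\G\cap\mathbb Z^d$. In the state $y$, the particle $a=(k,i)$ jumps to the right by one at the rate
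\begin{equation}\label{rates}
\begin{split}
\qq_a(y):=\prod_{j=1}^{k-1}&\bigg(1+\frac{\theta-1}{y^{(k)}_i-y^{(k-1)}_j+\theta(i-j-1)+1}\bigg)\\
&\cdot\prod_{j\ne i}\bigg(1-\frac{\theta-1}{y^{(k)}_i-y^{(k)}_j+\theta(i-j)}\bigg),
\end{split}
\end{equation}
unless it occupies the position of its right parent, in which case $\qq_a(y):=0$. When it jumps, it pushes along those of the particles $(k+1,i+1),(k+2,i+2),\ldots$ that share its position. This is the multilevel Jack chain of \cite{GS}, slowed down by the factor $\theta$ and with rows listed in increasing order. We have evaluated the skew Jack polynomials in its rates by the product formulas of \cite[Chapter VI]{Ma}.

\begin{theorem}\label{jack}
Let $\beta>0$ and let $Y^\eps$ be copies of $Y$ with $\eps Y^\eps(0)\to x\in\G$ as $\eps\downarrow0$. Then $X^\eps(t):=\eps Y^\eps(t/\eps^2)-(t/\eps)(1,\ldots,1)$ converges in law, in the Skorokhod space, to the solution started at $x$.
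\end{theorem}

\begin{rmk}
It was expected in \cite{GS}, \cite{RS} that Dirichlet forms are not applicable here. Our key observation is that $\A=\frac1{2\rho}\operatorname{div}(\rho(I+S)\nabla)$ for a \emph{bounded} antisymmetric matrix field $S$, which also encodes the oblique reflection. This is reminiscent of the skew symmetry condition in \cite{HW}. Several further ideas are borrowed. The induction over the faces of a cone follows \cite{TW}, and the excursion argument at the apex follows \cite{BP}, \cite{KW}. Combining an order with uniqueness in law to get pathwise uniqueness is classical in dimension one, see \cite{LG}.
\end{rmk}

The paper is organized as follows. Section \ref{sec:prelim} derives the divergence form, and Section \ref{sec:weak} proves weak existence and uniqueness. Parts (c) and (d) of Theorem \ref{main} are proved in Section \ref{sec:int}, and Theorem \ref{jack} in Section \ref{sec:jack}. Section \ref{sec:path} establishes pathwise uniqueness. Throughout, $C$ is a constant that may change from line to line, and $\asymp$ denotes equality up to such constants.

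\section{Preliminaries on the generator}\label{sec:prelim}

Let $x\in\rr^k$ and $y\in\rr^{k-1}$ interlace strictly, and put $P(z):=\prod_i(z-x_i)$, $Q(z):=\prod_j(z-y_j)$. Define $w,\zeta,\xi$ by
\begin{equation}\label{pf}
\frac{Q(z)}{P(z)}=\sum_i\frac{w_i}{z-x_i},\qquad\frac{P(z)}{Q(z)}=z-\zeta-\sum_j\frac{\xi_j}{z-y_j},
\end{equation}
so that $w_i=Q(x_i)/P'(x_i)$ and $\xi_j=-P(y_j)/Q'(y_j)$. We recall two classical changes of variables (see \cite{An}, \cite[Chapter 4]{Fo}).
\begin{itemize}
\item For fixed $x$, the map $y\mapsto w$ is a diffeomorphism onto the open simplex, with Jacobian $\Delta(y)/\Delta(x)$. It takes $\Lambda(x,y)\,\dd y$ to the Dirichlet distribution.
\item For fixed $y$, the map $x\mapsto(\zeta,\xi)$ is a diffeomorphism onto $\rr\times(0,\infty)^{k-1}$, with Jacobian $\Delta(x)/\Delta(y)$. It takes $\Lambda^*(y,x)\,\dd x$ to a constant multiple of $\prod_j\xi_j^{\theta-1}\,\dd\zeta\,\dd\xi$, where
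\[
\Lambda^*(y,x):=\Delta(x)^{2\theta}\Lambda(x,y)\Delta(y)^{-2\theta}.
\]
\end{itemize}

\begin{lemma}\label{M}
Let $M_{ij}:=w_i\xi_j/(x_i-y_j)^2$. Then $M_{ij}=\partial y_j/\partial x_i$ at fixed $w$, and $M_{ij}=\partial x_i/\partial y_j$ at fixed $(\zeta,\xi)$. The entries of $M$ are positive, its row and column sums are at most $1$, and
\begin{equation}\label{Mprod}
M_{ij}=\prod_{l\ne j}\Big(1+\frac{x_i-y_j}{y_j-y_l}\Big)\prod_{l\ne i}\Big(1+\frac{y_j-x_i}{x_i-x_l}\Big).
\end{equation}
\end{lemma}

\noindent\textbf{Proof.} The first function in \eqref{pf} vanishes at $y_j$ with derivative $-1/\xi_j$, and the second vanishes at $x_i$ with derivative $1/w_i$. Implicit differentiation gives the two descriptions of $M_{ij}$. Computing the same two derivatives from the right-hand sides in \eqref{pf} gives $\sum_iM_{ij}=1$ and $\sum_jM_{ij}=1-w_i$. Formula \eqref{Mprod} follows by inserting the values of $w_i$ and $\xi_j$. \ep

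\medskip

We need to study, along with the original system, its blow-ups at boundary points. Let $\mathcal L$ be the set of differences of two coordinates on the same level or on adjacent levels, with signs chosen to make them nonnegative on $\G$. Each $\ell\in\mathcal L$ is a sum of gaps, and $\rho$ is a constant times a product of powers of such forms. Let $\Upsilon$ be the sum of $1/\ell$ over the differences $\ell$ within a level.

For $p\in\G$, call an edge $e$ \emph{tight} if $g_e(p)=0$, and let $E(p)$ be the set of tight edges. Regarding the gaps as linear forms, set
\[
K_p:=\{x:\ g_e(x)\ge0,\ e\in E(p)\},\qquad V_p:=\{x:\ g_e(x)=0,\ e\in E(p)\}.
\]
Define $b^p$, $\A_p$, $\rho_p$, $\Upsilon_p$ and $\delta^p_a$ by keeping only the terms and factors whose linear form vanishes at $p$. All of them are invariant under translations by $V_p$, and the denominators in $b_a^p$ are at least $\delta_a^p$ in absolute value on $K_p$. These data define $\D_p$, $\mu_p$ and the notion of a solution in the same way as before. We refer to them as the \emph{model $p$}. The original system is the model $0$. Balls and volumes are understood within the model at hand.

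\begin{proposition}\label{div}
For every $p\in\G$ there is a smooth bounded antisymmetric matrix field $S_p$ on $K_p^\circ$ such that
\begin{equation}\label{divform}
\A_pf=\frac1{2\rho_p}\operatorname{div}\big(\rho_p(I+S_p)\nabla f\big).
\end{equation}
Moreover, with $(\ee_a)$ the standard basis, every $e=(c,a)\in E(p)$ satisfies
\begin{equation}\label{flux}
|S_p(\ee_a-\ee_c)+\ee_a+\ee_c|\le Cg_e\Upsilon_p.
\end{equation}
\end{proposition}

\noindent\textbf{Proof. Step 1.} Let $p=0$. Write $M^k$ for the matrix of Lemma \ref{M} associated with $(x^{(k)},x^{(k-1)})$. For $k>m$, let the block $(k,m)$ of $S$ be
\[
M^{k,m}:=M^kM^{k-1}\cdots M^{m+1},
\]
let the block $(m,k)$ be $-(M^{k,m})^\top$, and let the diagonal blocks vanish. By Lemma \ref{M}, $S$ is bounded.

Fix a particle $a$ on level $k$ and factor $\rho=\rho^-\Delta(x^{(k)})^{2\theta}\rho^+$, where
\[
\rho^-:=\prod_{m=2}^k\Lambda(x^{(m)},x^{(m-1)}),\qquad\rho^+:=\prod_{m=k+1}^N\Lambda^*(x^{(m-1)},x^{(m)}).
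\]
As a density in the levels below $k$, the function $\rho^-$ is the image of a fixed measure in the $w$ variables under a diffeomorphism that has $x^{(k)}$ as a parameter. By Lemma \ref{M} and the chain rule, varying $x_a$ moves a lower coordinate $x_c$ with velocity $S_{ac}$. Similarly, $\rho^+$ is the image of a fixed measure in the $(\zeta,\xi)$ variables, and a higher coordinate $x_c$ moves with velocity $S_{ca}$. The two continuity equations read
\[
\partial_a\rho^-+\sum_{c\text{ lower}}\partial_c(\rho^-S_{ac})=0,\qquad
\partial_a\rho^++\sum_{c\text{ higher}}\partial_c(\rho^+S_{ca})=0.
\]
The coefficient of $\partial_af$ on the right-hand side of \eqref{divform} is therefore
\[
\frac1{2\rho}\Big(\partial_a\rho+\sum_c\partial_c(\rho S_{ca})\Big)=\frac12\,\partial_a\log\frac{\rho\rho^-}{\rho^+}=\partial_a\log\big(\rho^-\Delta(x^{(k)})^\theta\big)=b_a.
\]
The second order terms agree because $S$ is antisymmetric.

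\medskip

\noindent\textbf{Step 2.} Let $a=(k,i)$ and $c=(k-1,j)$. The components of $S(\ee_a-\ee_c)$ on the levels $k$ and $k-1$ are $-M^k\ee_j$ and $-(M^k)^\top\ee_i$. On a level $l>k$ and a level $m<k-1$ they are, respectively,
\[
M^{l,k}(\ee_i-M^k\ee_j)\quad\text{and}\quad(M^{k-1,m})^\top\big(\ee_j-(M^k)^\top\ee_i\big).
\]
The bounds on the row and column sums show that $|M^k\ee_j-\ee_i|$ and $|(M^k)^\top\ee_i-\ee_j|$ are at most $2(1-M^k_{ij})$. Also $1-M^k_{ij}\le Cg_e\Upsilon$, by \eqref{Mprod} if $g_e\Upsilon\le1$ and trivially otherwise. This proves \eqref{flux}.

\medskip

\noindent\textbf{Step 3.} For general $p$, let $x\in K_p^\circ$. Each $M^k_{ij}$ is a bounded product of integer powers of forms in $\mathcal L$. Hence $S(p+\eps x)$ converges as $\eps\downarrow0$, locally uniformly with all derivatives, and we call the limit $S_p(x)$. In the same sense $\eps b(p+\eps x)\to b^p(x)$ and $\eps\Upsilon(p+\eps x)\to\Upsilon_p(x)$, while $\rho(p+\eps x)$, suitably normalized, tends to $\rho_p(x)$. Both assertions pass to the limit. \ep

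\begin{lemma}\label{volume}
The function $(1+\Upsilon_p)\rho_p$ is integrable on bounded subsets of $K_p$. The measure $\mu_p$ is doubling: $\vol(x,2r)\le C\vol(x,r)$. If $\theta>1$, then in the model $0$ every edge satisfies
\begin{equation}\label{invgap}
\int_{\bb(x,r)}g_e^{-1}\,\dd\mu\le C\vol(x,r)/r.
\end{equation}
\end{lemma}

\noindent\textbf{Proof.} In \eqref{pf} one has $|x|^2=|y|^2+\zeta^2+2\sum_j\xi_j$. By the two changes of variables, $e^{-|x^{(N)}|^2/2}\mu$ is thus a finite measure. Under it, level $k$ has a density proportional to $\Delta(x)^{2\theta}e^{-|x|^2/2}$, and the vector $w$ of $(x^{(k)},x^{(k-1)})$ is Dirichlet and independent of level $k$. In particular, $\Upsilon$ is integrable. All factors in
\[
w_i=\prod_{j<i}\frac{x_i-y_j}{x_i-x_j}\prod_{j\ge i}\frac{y_j-x_i}{x_{j+1}-x_i}
\]
are at most $1$. So $1/g_e\le1/(w_i\ell)$ for $e=(c,(k,i))$ and a difference $\ell$ within level $k$. Hence $1/g_e$ is integrable when $\theta>1$, as was also shown in \cite{BS}. Near $p$ we have $K_p=\G$ and $\rho_p\asymp\rho$. Homogeneity and $V_p$-invariance then give the first assertion.

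Now let $\omega=\prod\ell^{\alpha_\ell}$ be any product of powers of forms in $\mathcal L$ vanishing at $p$ that is integrable on bounded subsets of $K_p$. The other two assertions follow from the claim
\begin{equation}\label{volest}
\int_{\bb(x,r)}\omega(z)\,\dd z\asymp r^d\prod(\ell(x)+r)^{\alpha_\ell},\quad x\in K_p,\ r>0.
\end{equation}
By scaling, take $r=1$. Mark the coordinates of $x$ on the real line, shorten to $4$ every spacing that exceeds $4$, and translate the smallest coordinate to $0$. This yields a point $x'$ in a fixed compact subset of $K_p$. For each relevant $\ell$, either $\ell(x')=\ell(x)$ or both numbers are at least $4$. For $|z|<1$ it follows that $x+z\in K_p$ if and only if $x'+z\in K_p$, and then
\[
\frac{\ell(x+z)}{\ell(x)+1}\asymp\frac{\ell(x'+z)}{\ell(x')+1}.
\]
So it suffices to prove \eqref{volest} for $r=1$ and $x$ in a compact set, where it is clear. \ep

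\begin{lemma}\label{poincare}
For every smooth $f$ and every ball $\bb$ of radius $r$ in $K_p$,
\[
\inf_{m\in\rr}\int_\bb|f-m|^2\,\dd\mu_p\le Cr^2\int_\bb|\nabla f|^2\,\dd\mu_p.
\]
\end{lemma}

\noindent\textbf{Proof.} Fix $v$ with $g_e(v)\ge3$ for all $e\in E(p)$. Let $f_s(x)$ be the Lebesgue average of $f(x+s(v+z))$ over $|z|<1$. At these points $\ell\asymp\ell(x)+s$, so $\rho_p\asymp\vol(x,s)/s^d$ by \eqref{volest}. Therefore
\[
|\partial_sf_s(x)|^2+|\nabla f_s(x)|^2\le CF_s(x),\qquad F_s(x):=\frac1{\vol(x,s)}\int_{\bb(x,Cs)}|\nabla f|^2\,\dd\mu_p.
\]
For $x\in\bb=\bb(x_0,r)$ we deduce, using the convexity of $\bb$,
\[
|f(x)-f_r(x_0)|^2\le Cr\int_0^rF_s(x)\,\dd s+Cr^2\sup_\bb F_r.
\]
Integrating over $\bb$, and using Fubini's theorem and doubling, we obtain the inequality with $\bb(x_0,Cr)$ on the right-hand side. In a doubling geodesic space this weak form implies the stated one \cite[Section 9]{HK}. \ep

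\medskip

The final ingredient is due to Lierl and Saloff-Coste \cite[Corollaries 4.18 and 5.8]{LS}, who extended work of Sturm \cite{St}. We state the special case that we need. In it the form is strongly local, and the intrinsic distance is a multiple of the Euclidean one.

\begin{proposition}\label{LSC}
Let $K$ be a closed convex cone with nonempty interior. Let $\mu$ be a Radon measure on $K$ with a density that is positive and continuous on $K^\circ$. Assume that $\mu$ is doubling and satisfies the inequality of Lemma \ref{poincare}. Let $S$ be a bounded measurable antisymmetric matrix field. Then the closure of
\[
\mathcal E(f,h):=\frac12\int_K\nabla h\cdot(I+S)\nabla f\,\dd\mu,\quad f,h\in C_c^\infty(\rr^d),
\]
is a non-symmetric Dirichlet form on $L^2(\mu)$. Its semigroup has a kernel that is continuous on $(0,\infty)\times K\times K$ and satisfies \eqref{gauss}.
\end{proposition}

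\section{Weak existence and uniqueness}\label{sec:weak}

By Section \ref{sec:prelim}, Proposition \ref{LSC} applies to $(K_p,\mu_p,S_p)$. We write $T_p(t)$ for the integral operators with the resulting kernel. By \eqref{gauss} and doubling, they map bounded functions to continuous ones and preserve $C_0(K_p)$.

\begin{proposition}\label{exist}
The operators $T_p(t)$ form the Feller semigroup of a continuous process, which satisfies (i) and solves the martingale problem for $(\A_p,\D_p)$. Every continuous process with the latter two properties is a solution of the model $p$.
\end{proposition}

\noindent\textbf{Proof. Step 1.} We start with two properties of the algebra $\D_p$. Let $x\in K_p$ and $e=(c,a)\in E(p)$. Collapsing the interval between $x_a$ and $x_c$ to a point moves $x$ by at most $Cg_e(x)$, to a point of $K_p$ with $g_e=0$. Thus, for $f\in\D_p$,
\begin{equation}\label{neumann}
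|\partial_af|\le C\|D^2f\|_\infty\,\delta_a^p,\qquad|\A_pf|\le C\|D^2f\|_\infty.
\end{equation}
Next, pick smooth functions $\chi_k$ with values in $[0,1]$, equal to $1$ on $[-k,k]$ and supported in $(-k-1,k+1)$. For $q\in K_p$ put
\[
\chi_{q,r}(x):=\prod_{k,i}\chi_k\big((x^{(k)}_i-q^{(k)}_i)/r\big).
\]
If $\partial_a\chi_{q,r}(x)\ne0$, with $a$ on level $k$ and $c$ a parent of $a$, then $|x_c-q_c|<kr<|x_a-q_a|<(k+1)r$. This rules out $x_a=x_c$ if $q_a=q_c$, and also if $q_a\ne q_c$ and $r$ is small. Hence $\chi_{q,r}\in\D_p$ for small $r$, and for all $r$ if $q=0$.

\medskip

\noindent\textbf{Step 2.} We claim that for $f\in\D_p$ and $h\in C_c^\infty(\rr^d)$,
\begin{equation}\label{ibp}
\mathcal E(f,h)=-\int h\,\A_pf\,\dd\mu_p.
\end{equation}
Let $\psi$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and put $\psi_\eps:=\prod_{e\in E(p)}\psi(g_e/\eps)$. By \eqref{divform}, the identity holds with $h\psi_\eps$ in place of $h$. For $e=(c,a)$, \eqref{flux} gives
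\begin{equation}\label{normal}
|\nabla g_e\cdot(I+S_p)\nabla f|\le2|\partial_af|+Cg_e\Upsilon_p|\nabla f|.
\end{equation}
By \eqref{neumann}, the term containing $\nabla\psi_\eps$ is thus at most $C\sum_e\int_{\{g_e\le2\eps\}}|h|(1+\Upsilon_p)\,\dd\mu_p$. This tends to $0$ by Lemma \ref{volume}, and \eqref{ibp} follows.

Consequently $f$ is in the domain of the $L^2$ generator, and
\begin{equation}\label{dynkin}
T_p(t)f-f=\int_0^tT_p(s)\A_pf\,\dd s
\end{equation}
holds almost everywhere. By continuity it holds everywhere. Taking $f=\chi_{0,r}$ with $r\to\infty$ and using \eqref{neumann}, we get $T_p(t)1=1$. Together with \eqref{gauss}, this shows that $T_p$ is a Feller semigroup whose process satisfies $\E|X(t)-X(s)|^4\le C|t-s|^2$. By Kolmogorov's criterion the paths can be taken continuous, and
\begin{equation}\label{exit}
\pp\Big(\sup_{u\le t}|X(u)-X(0)|\ge s\Big)\le Ct^2/s^4.
\end{equation}
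Property (i) holds since $\mu_p(\partial K_p)=0$. The martingale property follows from \eqref{dynkin}.

\medskip

\noindent\textbf{Step 3.} Let $X$ be continuous, satisfy (i), and solve the martingale problem, with martingales $M^f$. As $\D_p$ is an algebra, $\dd\langle M^f,M^h\rangle=\nabla f\cdot\nabla h(X)\,\dd t$. Partition $K_p^\circ$ into relatively compact Borel sets $A_n$. Choose $f_{n,a}\in C_c^\infty(K_p^\circ)$ equal to $x_a$ near $\overline{A_n}$, and set
\[
B_a:=\sum_n\int1_{A_n}(X)\,\dd M^{f_{n,a}}.
\]
By (i) and L\'evy's theorem, $B$ is a standard Brownian motion. Comparing brackets gives $M^f=\int\nabla f(X)\cdot\dd B$ for all $f\in\D_p$. If $\delta_a^p(q)>0$ and $r$ is small, then $x_a\chi_{q,r}$ belongs to $\D_p$ and equals $x_a$ near $q$. So \eqref{SDE} holds while $X$ stays near $q$. Countably many such neighborhoods cover $\{\delta_a^p>0\}$, which gives (ii). \ep

\medskip

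We call the process of Proposition \ref{exist} the \emph{reference process} and denote its expectations by $\mathbf E_x$. For $\lambda>0$, a bounded Borel function $h$ is \emph{$\lambda$-harmonic} in an open set $O\subset K_p$ if $h(y)=\mathbf E_y[e^{-\lambda\sigma}h(X(\sigma))]$ for all $y\in O$ and all stopping times $\sigma$ not exceeding the exit time from $O$. The next lemma is a standard consequence of \eqref{gauss} (cf.\ \cite{FS}).

\begin{lemma}\label{harnack}
There are $\kappa>0$ and $C=C(\lambda)$ such that, for $r\le1$, every $h$ that is $\lambda$-harmonic in $\bb(x,r)$ and nonnegative on its closure satisfies $\sup h\le C\inf h$ over $\bb(x,\kappa r/2)$.
\end{lemma}

\noindent\textbf{Proof.} By doubling there is $\gamma$ such that $\vol(x,r)\le C(r/s)^\gamma\vol(y,s)$ for $|y-x|\le r$ and $s\le r$. Let $\kappa<1/2$ and $\bb':=\bb(x,\kappa r)$, and let $\bar h$ be the $\mu_p$-average of $h$ over $\bb'$. Kill the process when it leaves $\bb(x,r)$. By the strong Markov property and \eqref{gauss}, its transition density at time $\kappa^2r^2$ between points of $\bb'$ is at least
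\[
\frac1{\vol(x,r)}\Big(\frac1C-C\sup_{s\le\kappa^2r^2}(r^2/s)^{\gamma/2}e^{-r^2/(4Cs)}\Big),
\]
with $C$ independent of $\kappa$. Fixing $\kappa$ small, we obtain $\bar h\le C\inf_{\bb'}h$.

For $y\in\bb'$ let $s(y):=(\kappa r-|y-x|)/2$, and put $H:=\sup_{y\in\bb'}(s(y)/r)^\gamma h(y)$. Stop the process started at $y$ at time $\eta s(y)^2$ or at the exit from $\bb(y,s(y))$, whichever comes first. On the closure of that ball $s(\cdot)\ge s(y)/2$. Hence \eqref{gauss} and \eqref{exit} give $H\le C_\eta\bar h+C\eta^22^\gamma H$. For small $\eta$ this yields $H\le C\bar h$, and the lemma follows. \ep

\medskip

Let $\pi$ be the orthogonal projection onto $V_p^\perp$.

\begin{lemma}\label{recover}
For any solution of the model $p$, the law of $X$ determines that of $(X,B)$, and the law of $\pi X$ determines that of $(\pi X,\pi B)$.
\end{lemma}

\noindent\textbf{Proof.} Let $J_n$ be the union of the successive time intervals that start when the distance from $X$ to $\partial K_p$ is at least $2/n$ and end when it has dropped to $1/n$. By (ii), $\int_0^t1_{J_n}\,\dd B$ is a finite sum of increments of $X-\int b^p(X)\,\dd u$. It is therefore an explicit functional of $X$, and its projection is an explicit functional of $\pi X$. By (i) it converges to $B(t)$ in $L^2$. \ep

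\begin{proposition}\label{unique}
For all $p\in\G$ and $x\in K_p$, the solution of the model $p$ started at $x$ is unique in law.
\end{proposition}

\noindent\textbf{Proof.} Solutions remain solutions under conditioning on the past at a stopping time, and under concatenation. We use induction on $|E(p)|$. If $E(p)=\emptyset$, then $X=x+B$. Otherwise, let $Z:=\pi X$ and let $\tau$ be the first time that $Z=0$.

\medskip

\noindent\textbf{Step 1.} We show that the law of $X(\cdot\wedge\tau)$ is unique. Let $q\in K_p\setminus V_p$ and $p':=p+\eps q$ with $\eps>0$ small. Then $E(p')=\{e\in E(p):g_e(q)=0\}$ is a proper subset of $E(p)$. On a small closed ball around $q$, the cones $K_p$ and $K_{p'}$ coincide, $\delta^p_a$ and $\delta_a^{p'}$ have the same zeros, and $b^p-b^{p'}$ is bounded.

Consider a solution started in this ball, up to its exit time or a fixed time, whichever comes first. A Girsanov transformation removes the drift $b^p-b^{p'}$. Continuing afterwards with the reference process of the model $p'$, we get a solution of that model. By the induction hypothesis and Lemma \ref{recover}, its joint law with its Brownian motion is unique. Undoing the transformation, we see that the law of $X$ up to the exit from the ball is unique. The usual localization argument \cite[Section 6.6]{SV} gives uniqueness up to $\tau$.

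\medskip

\noindent\textbf{Step 2.} The process $Z$ lives in the convex cone $K':=K_p\cap V_p^\perp$. This cone contains no line, so its intersections with spheres are connected. Fix $\lambda>0$. For $0\le\phi\in C_c(K'\setminus\{0\})$ define
\[
h_\phi(y):=\mathbf E_y\int_0^\tau e^{-\lambda t}\phi(Z(t))\,\dd t,\qquad\nu(\phi):=\E\int_\tau^\infty e^{-\lambda t}\phi(Z(t))\,\dd t,
\]
where $\nu$ refers to an arbitrary solution started at $x$. By Step 1, $h_\phi$ depends only on $\pi y$. Fix one such function $\phi_0\not\equiv0$ and write $h_0:=h_{\phi_0}$. Choose $r_0<1$ such that $\phi$ and $\phi_0$ vanish on $\{|z|\le2r_0\}$. Then $h_\phi$ and $h_0$ are $\lambda$-harmonic in $\{0<|\pi y|<2r_0\}$ and vanish on $V_p$.

For $r\le r_0$, let $\sigma_1<\sigma_2<\cdots$ be the successive times at which $|Z|$ reaches $r$ after a new visit to $0$. By Step 1,
\begin{equation}\label{exc}
\nu(\phi)=\sum_n\E\big[e^{-\lambda\sigma_n}h_\phi(X(\sigma_n))\big].
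\end{equation}
By Lemma \ref{harnack}, $h_0$ is either positive or identically zero on $\{0<|z|\le r_0\}$. In the second case, \eqref{exc} would give $\nu(\phi_0)=0$ for the reference process started at $0$, contradicting \eqref{gauss}. So $h_0$ is positive there.

Let $m(r)$ and $\bar m(r)$ be the infimum and the supremum of $h_\phi/h_0$ on $\{|z|=r\}$. They are finite by Lemma \ref{harnack}. Stopping when $|Z|\in\{0,r\}$ shows that
\[
m(r)h_0\le h_\phi\le\bar m(r)h_0\quad\text{on }\{|z|\le r\}.
\]
Apply Lemma \ref{harnack} to $h_\phi-m(r)h_0$ and to $h_0$ along chains of balls centered on $\{|z|=r/2\}$. The number of balls does not depend on $r$, so
\[
\bar m(r/2)-m(r)\le C\big(m(r/2)-m(r)\big).
\]
Hence $\bar m(r/2)-m(r/2)\le(1-1/C)(\bar m(r)-m(r))$. Thus $m(r)$ and $\bar m(r)$ have a common limit $m_\phi$ as $r\downarrow0$, and \eqref{exc} gives $\nu(\phi)=m_\phi\,\nu(\phi_0)$.

The numbers $m_\phi$ do not depend on the solution, so $\nu$ is determined on $K'\setminus\{0\}$ up to a constant factor. By (i), its mass on this set is $\E[e^{-\lambda\tau}]/\lambda$, which is determined by Step 1. Therefore $\E\int_0^\infty e^{-\lambda t}\phi(Z(t))\,\dd t$ depends only on $\lambda$, $\phi$ and $\pi x$. Inverting the Laplace transform determines the fixed time laws of $Z$, and conditioning determines the law of $Z$.

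\medskip

\noindent\textbf{Step 3.} Let $v$ be a deterministic $V_p$-valued step function of compact support. Under the measure with density $\exp(\int v\cdot\dd B-\frac12\int|v|^2\,\dd t)$, the pair $(X-\int_0^\cdot v,\,B-\int_0^\cdot v)$ is a solution started at $x$, with the same projection $Z$. By Step 2, this change of measure does not affect the law of $Z$. Since $v$ is arbitrary, $Z$ is independent of $B-\pi B$. In view of Lemma \ref{recover}, the law of $(Z,B)$ is unique.

Each connected component of the graph with edge set $E(p)$ contains a particle $a$ without tight edges to its parents, namely any particle on its lowest level. For such a particle, (ii) gives $X_a=x_a+B_a$. The process $Z$ determines all differences of coordinates within a component. So $X$ is a fixed function of $(Z,B)$, and its law is unique. \ep

\medskip

Taking $p=0$ in Propositions \ref{exist} and \ref{unique} proves weak existence, uniqueness in law, and Theorem \ref{main}(b). It also follows that every solution is a Markov process, with semigroup $T=T_0$, with respect to its given filtration.

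\section{Intertwining and the semimartingale property}\label{sec:int}

\noindent\textbf{Proof of Theorem \ref{main}(c). Step 1.} The adjoint semigroup $\widehat T(t)$ in $L^2(\mu)$ corresponds to the matrix $-S$, so Proposition \ref{LSC} applies to it as well. Its generator has the drift $\nabla\log\rho-b$, whose components on level $N$ are those of $\theta\nabla\log\Delta(x^{(N)})$. Thus, on functions $\bar f(x):=f(x^{(N)})$, it acts as the generator $A$ of \eqref{DBM} with $k=N$.

Let $f\in C_c^\infty(\rr^N)$ be symmetric. Then $Af$ is bounded, and $\bar f$ has compact support in $\G$. For $e=(c,a)$, the analogue of \eqref{normal} for $-S$ has $\partial_c$ in place of $\partial_a$. Since a parent never lies on level $N$, we have $\partial_c\bar f=0$. Step 2 in the proof of Proposition \ref{exist} therefore applies, and gives
\[
\widehat T(t)\bar f=\bar f+\int_0^t\widehat T(s)\overline{Af}\,\dd s.
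\]
Using radial cutoffs and the Gaussian upper bound, we extend this to all symmetric polynomials $f$.

We now use the moment argument of \cite[Section 3]{RS}. The operator $A$ lowers the degree of a symmetric polynomial by $2$, so $\widehat T(t)\bar f$ equals the finite sum $\sum_nt^n\overline{A^nf}/n!$. By It\^o's formula the same holds for $\overline{P^{(N)}(t)f}$. A law on $\mathcal W^{(N)}$ with Gaussian tails is determined by its symmetric moments. Hence $\widehat T(t)\bar f=\overline{P^{(N)}(t)f}$ for all bounded Borel $f$.

\medskip

\noindent\textbf{Step 2.} The semigroup $P^{(N)}$ is symmetric with respect to $m(\dd y):=\Delta(y)^{2\theta}\dd y$ (see \cite{RV}, \cite{De}), and $\mu=m\LL$. For $f\in C_c(\mathcal W^{(N)})$ and $h\in C_c(\G)$ we find
\[
\int f\,\LL T(t)h\,\dd m=\int h\,\widehat T(t)\bar f\,\dd\mu=\int(\LL h)\,P^{(N)}(t)f\,\dd m=\int f\,P^{(N)}(t)\LL h\,\dd m.
\]
Both $\LL T(t)h$ and $P^{(N)}(t)\LL h$ are continuous, so \eqref{int} follows. In particular, Gibbs laws are preserved. The kernel $\LL(y,\cdot)$ is carried by $\{x^{(N)}=y\}$. By the Rogers-Pitman criterion \cite{RP}, for a Gibbs initial law the process $X^{(N)}$ is therefore Markov with semigroup $P^{(N)}$. The first $k$ levels form a solution with a Gibbs initial law, so the same argument applies to $X^{(k)}$. \ep

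\bigskip

\noindent\textbf{Proof of Theorem \ref{main}(d). Step 1.} Let $\theta>1$. For every $f\in C_c^\infty(\rr^d)$ we have $|\A f|\le C(1+\sum_e1/g_e)$. By \eqref{invgap} and \eqref{gauss}, $\A f\in L^1(\mu)$, and $T(s)\A f$ is continuous and bounded by $C(1+s^{-1/2})$.

The proof of \eqref{ibp} works for such $f$, because the term containing $\nabla\psi_\eps$ is at most $C\sum_e\int_{\{g_e\le2\eps\}}|h|\,g_e^{-1}\,\dd\mu$. By approximation, \eqref{ibp} extends to bounded $h$ in the domain of $\mathcal E$. Taking $h=\widehat T(s)h'$ with $h'\in C_c(\G)$ and integrating in $s$ gives \eqref{dynkin}, first almost everywhere and then everywhere. Thus $\int_0^t|b(X)|\,\dd u$ has finite expectation, and $X-X(0)-\int b(X)\,\dd u$ is a standard Brownian motion. It equals $B$, by the proof of Lemma \ref{recover}.

\medskip

\noindent\textbf{Step 2.} Let $\theta<1$ and $a\ne(1,1)$, and suppose that $X_a$ is a semimartingale on $[s,t]$. By (ii), its finite variation part has the density $b_a(X)$ on $\{\delta_a(X)>0\}$. Hence $\int_s^t|b_a(X)|\,\dd u<\infty$ almost surely.

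Choose an edge $e=(c,a)$ and a point $p$ with $E(p)=\{e\}$. In the model $p$, the process $R:=g_e(X)/\sqrt2$ is an instantaneously reflecting Bessel process of dimension $\theta$. Indeed, such a process provides a solution, and Proposition \ref{unique} applies. As $\theta<1$, the process $R$ hits $0$, and $\int\dd u/R$ diverges on every interval starting at a zero \cite[Exercise XI.1.26]{RY}. By \eqref{gauss}, $X((s+t)/2)$ lies arbitrarily close to $p$ with positive probability. Near $p$, the original system and the model $p$ have locally equivalent laws, by Step 1 in the proof of Proposition \ref{unique}. So $\int_s^t|b_a(X)|\,\dd u=\infty$ with positive probability, a contradiction. \ep

\section{Convergence of the Jack chains}\label{sec:jack}

The following stability lemma is used again in Section \ref{sec:path}.

\begin{lemma}\label{stab}
Let $X^\eps$ be adapted c\`adl\`ag $\G$-valued processes with $X^\eps(0)\to x$ and with jumps tending to $0$ uniformly. Let $B^\eps$ be L\'evy processes in the same filtrations, converging in law to a standard Brownian motion. Suppose that for all $a$ and all $\eta,t_0>0$,
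\begin{equation}\label{approx}
\sup\Big|X^\eps_a(t)-X^\eps_a(s)-\int_s^tb_a(X^\eps(u))\,\dd u-B^\eps_a(t)+B^\eps_a(s)\Big|\longrightarrow0
\end{equation}
in probability, where the supremum is over the intervals $[s,t]\subset[0,t_0]$ on which $\delta_a(X^\eps)\ge\eta$. Then $(X^\eps,B^\eps)$ is tight. Every limit point $(X,B)$ is continuous and satisfies (ii), and $B$ is a Brownian motion in the filtration of $(X,B)$. The same holds jointly for several such families with common $B^\eps$ and common filtrations.
\end{lemma}

\noindent\textbf{Proof.} Let $\omega_a$ and $\omega_B$ be the maximal oscillations of $X^\eps_a$ and $B^\eps$ over subintervals of $[0,t_0]$ of length $h$. During such a subinterval, each parent $c$ of $a$ stays in a spatial interval of length $\omega_c$. Removing the $\eta$-neighborhoods of these intervals from $\rr$ leaves at most three pieces. While $X_a^\eps$ stays in one piece, \eqref{approx} applies and $|b_a|\le C/\eta$. Therefore
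\[
\omega_a\le C\Big(\sum_c\omega_c+\eta+\omega_B+h/\eta\Big)+o(1),
\]
with $C$ independent of $\eta$ and with $o(1)\to0$ in probability as $\eps\downarrow0$. Induction on the level gives tightness and the continuity of limit points. Property (ii) follows from \eqref{approx}, since $b_a$ is uniformly continuous on $\{\delta_a\ge\eta\}$. The independence of the increments of $B^\eps$ from the past is preserved in the limit. \ep

\medskip

\noindent\textbf{Proof of Theorem \ref{jack}. Step 1.} Let $\Pi_a$ be independent Poisson point processes of unit intensity on $[0,\infty)^2$. We let $a$ initiate a jump at time $t$ if $(t,u)\in\Pi_a$ for some $u\le\qq_a(Y^\eps(t-))$. Put
\[
B^\eps_a(t):=\eps\,\Pi_a([0,t/\eps^2]\times[0,1])-t/\eps.
\]
While $\delta_a(X^\eps)\ge\eta$, the particle $a$ is not pushed, and $\qq_a=1+\eps b_a(X^\eps)+O(\eps^2)$ by \eqref{rates}. During such times, $X_a^\eps-B_a^\eps$ has the drift $b_a(X^\eps)+O(\eps)$, and its martingale part has variance $|\qq_a-1|=O(\eps)$ per unit of time. Doob's inequality gives \eqref{approx}. By Lemma \ref{stab} and Proposition \ref{unique}, it remains to verify (i) for a limit point $X$.

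\medskip

\noindent\textbf{Step 2.} We argue by induction on the level. Assume that the gaps within the first $k-1$ levels of $X$ are positive at almost all times. Let $e=(c,a)$ with $a$ on level $k$. Let $O$ be the set on which those lower gaps exceed $\eta$ and $g_e<\eta'$, where $\eta'$ is small in terms of $\eta$. In $O$, the particle $c$ is not pushed, $\qq_c=1+O(\eps)$, and only $c$ can push $a$.

Write $G$ for the gap $g_e$ of the chain in lattice units, and $G'$ for the gap between $c$ and its other child. Put $\theta_0:=\min(\theta,1)$. In $O$, up to a factor $1+O(\eps)$, the rate $\qq_a$ equals
\begin{align*}
\frac{G+\theta}{G+1}\cdot\frac{G+G'+1}{G+G'+\theta}&\ge\frac{G+\theta_0}{G+1}&&\text{if $c$ is the left parent},\\
\frac{G}{G+\theta-1}\cdot\frac{G+G'+2\theta-1}{G+G'+\theta}&\le\frac G{G+\theta_0-1}&&\text{if $c$ is the right parent and $G\ge1$}.
\end{align*}
Define $u(0):=0$, and let $u(G+1)-u(G)$ be $G+1$ in the first case and $G+\theta_0$ in the second. In both cases the generator of the chain applied to $u(G)$ is at least $\theta_0-C\eps(G+1)$. This is at least $\theta_0/2$ if $\eta'$ and $\eps$ are small.

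So, in the rescaled time and while in $O$, the process $\Xi:=\eps^2u(G)=g_e(X^\eps)^2/2+O(\eps)$ has drift at least $\theta_0/2$. Its jumps are $O(\eps)$, and its predictable quadratic variation grows at a rate of at most $C(\Xi+\eps^2)$. Let $\varphi(\xi):=h^\kappa(\xi+h)^{1-\kappa}$ with $0<h<1$. If $\kappa\in(0,1/2)$ is fixed small enough, and $\eps$ is small in terms of $h$, Taylor's formula shows that $\varphi(\Xi)$ has drift at least
\[
(\theta_0/2-C\kappa)\,\varphi'(\Xi)\ge\frac{\theta_0}{16}\,1_{\{\Xi\le h\}}.
\]
Moreover, $0\le\varphi(\Xi)\le Ch^\kappa$ up to the exit from $O$. Thus the expected time spent in $\{\Xi\le h\}$ between a fixed time $s$ and the next exit from $O$ is at most $Ch^\kappa$.

Let $\eps\downarrow0$, using Fatou's lemma, and then let $h\downarrow0$. We find that $X$ spends no time in $\{g_e=0\}$ between $s$ and its next exit from $O$. Taking the union over rational $s$ and $\eta$ completes the induction. \ep

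\medskip

Write $x\preceq x'$ if $x$ and $x'$ agree below level $N$ and $x^{(N)}_i\le x'^{(N)}_i$ for all $i$.

\begin{lemma}\label{mono}
Let $\theta\le1$ and $x\preceq x'$. There are solutions $X$ and $X'$ started at $x$ and $x'$, with the same filtration and the same Brownian motion, such that $X\preceq X'$ at all times. In particular, $T(t)$ preserves the class of bounded $\preceq$-increasing functions.
\end{lemma}

\noindent\textbf{Proof.} Run two chains from $\lfloor x/\eps\rfloor\preceq\lfloor x'/\eps\rfloor$ with the same $\Pi_a$. Their lower levels coincide. Suppose that $y\preceq y'$ and $y_a=y'_a$ for a particle $a$ on level $N$. Then $a$ is blocked in both chains or in neither, and the same holds for pushing. If it is not blocked, all factors in \eqref{rates} are positive. For $\theta\le1$ they are nondecreasing in $y_j^{(N)}$, $j\ne i$, so $\qq_a(y)\le\qq_a(y')$. Hence the order is preserved, and we pass to a joint limit as in the preceding proof. \ep

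\section{Pathwise uniqueness}\label{sec:path}

By the argument of Yamada and Watanabe \cite{YW}, it only remains to prove pathwise uniqueness. We use induction on $N$, the case $N=1$ being trivial. Two solutions $X,\widetilde X$ with the same starting point, filtration and Brownian motion then agree below level $N$.

\medskip

\noindent\textbf{Proof of Theorem \ref{main}(a) for $\beta>2$.} Fix level $N-1$ at a point $y$ with distinct coordinates, and consider the top level $x$ in the open box determined by $y$. The Jacobian matrix of the top level drift has the quadratic form
\begin{equation}\label{jac}
-(\theta-1)\Big(\sum_iu_iv_i^2+\sum_{i\ne l}\frac{v_iv_l}{(x_i-x_l)^2}\Big),\quad u_i:=\sum_j\frac1{(x_i-y_j)^2}-\sum_{l\ne i}\frac1{(x_i-x_l)^2}.
\end{equation}
By \eqref{pf}, $F(z):=(z-x_i)Q(z)/P(z)$ equals $w_i+\sum_{l\ne i}w_l(z-x_i)/(z-x_l)$. Hence
\[
u_i=-(\log F)''(x_i)\ge-\frac{F''(x_i)}{F(x_i)}=2\sum_{l\ne i}\frac{w_l}{w_i(x_i-x_l)^2}.
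\]
Since $2|v_iv_l|\le v_i^2w_l/w_i+v_l^2w_i/w_l$, the form \eqref{jac} is nonpositive. By Theorem \ref{main}(d), $|X-\widetilde X|^2$ is absolutely continuous. By (i) and the convexity of the box, its derivative is nonpositive almost everywhere. So $X=\widetilde X$. \ep

\bigskip

\noindent\textbf{Proof of Theorem \ref{main}(a) for $\beta\le2$.} Call $p\in\G$ \emph{good} if any two solutions started at $p$, with the same filtration and Brownian motion, agree up to an almost surely positive time. Conditioning at the first time of disagreement shows that, if all points of an open set are good, then pathwise uniqueness holds up to the exit from that set. We prove that every $p$ is good by induction on $|E(p)|$. If $E(p)=\emptyset$, the drift is smooth near $p$ and the claim is clear.

Otherwise, let $U$ be a ball around $p$ on whose closure the gaps $g_e$, $e\notin E(p)$, are positive. All points of $O:=U\setminus V_p$ are good by the induction hypothesis. Let $X$ and $\widetilde X$ be solutions started at $p$ and driven by $B$. We construct processes that dominate both of them and converge to a solution.

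\medskip

\noindent\textbf{Step 1.} We use two consequences of the Yamada-Watanabe construction. First, after enlarging the probability space, we can start a solution driven by $B$ at any stopping time, from any point known at that time. Second, a solution started in $O$ and stopped at the exit from $O$ is a fixed measurable function of its starting point and of $B$.

The latter fact yields a comparison principle. Let $X'$ be a solution driven by $B$ from a stopping time $\tau$ on, with $X'(\tau)\in O$ and $X(\tau)\preceq X'(\tau)$. Then $X\preceq X'$ until $X'$ leaves $O$. Indeed, by conditioning we may take $\tau=0$ and deterministic starting points. The law of $(X,B)$ is unique, so the joint law of $X$ and the stopped process $X'$ is the same as in Lemma \ref{mono}. The same applies to $\widetilde X$.

\medskip

\noindent\textbf{Step 2.} For small $\eps>0$ we define a process $X^\eps$ that starts at $p$ and has the same lower levels as $X$. Let $\sigma^\eps$ be the first time that one of $X,\widetilde X,X^\eps$ is outside of $U$. The process $X^\eps$ evolves as a solution driven by $B$, except for the following modifications before $\sigma^\eps$.

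\smallskip

\emph{Case 1: some particle $a$ on level $N$ has exactly one tight edge.} By the symmetry $x_i^{(k)}\mapsto-x_{k+1-i}^{(k)}$, we may assume that this edge leads to the left parent. Whenever $X^\eps$ reaches $V_p$, including at time $0$, we add $\eps\ee_a$ to it. The new point lies in $\G\setminus V_p$. Between two such jumps the process has to travel a distance of at least $\eps/2$. By \eqref{exit}, the jumps do not accumulate.

\smallskip

\emph{Case 2: every particle on level $N$ has zero or two tight edges.} Let $D$ be the sum of the gaps $g_e$ over the tight edges within the first $N-1$ levels. If a particle has two tight edges, then its parents are joined by tight edges to their common parent. Hence $\G\cap V_p=\G\cap\{D=0\}$.

Whenever $D(X)$ reaches $0$, we begin a waiting phase, which lasts until $D(X)=\eps$ or until $\sigma^\eps$. These phases do not accumulate, by continuity. During a phase, each top particle with two tight edges is placed on its right parent. This causes no jump, since the two parents coincide when the phase begins. Each of the other top particles follows $\dd X_a^\eps=C_0\,\dd t+\dd B_a$, where $C_0$ bounds the drifts $|b_a|$ of those particles on $U$.

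\smallskip

In both cases the modifications preserve the relations $X\preceq X^\eps$ and $\widetilde X\preceq X^\eps$. By Step 1, these relations hold on $[0,\sigma^\eps)$.

\medskip

\noindent\textbf{Step 3.} Condition \eqref{approx} holds with $B^\eps=B$. In Case 1, the jumps start from $\{\delta_a=0\}$ and have size $\eps$. In Case 2, a particle placed on its parent has $\delta_a=0$. For the other particles, the error is at most $2C_0$ times the Lebesgue measure of $\{t\le t_0:D(X(t))\le\eps\}$, which tends to $0$ by (i).

By Lemma \ref{stab}, along a subsequence $(X,\widetilde X,B,X^\eps,\sigma^\eps)$ converges in law to some $(X,\widetilde X,B,X^*,\sigma)$ with $\sigma\in[0,\infty]$. The process $X^*$ satisfies (ii), and $X,\widetilde X\preceq X^*$ on $[0,\sigma)$. Also $\sigma\ge\sigma'>0$, where $\sigma'$ is the first time that one of $X,\widetilde X,X^*$ leaves $U$.

We check (i) for $X^*$. Fix $t>0$ with $\pp(\sigma=t)=0$. Almost surely $X(t)\in\G^\circ$. On $\{\sigma>t\}$ we have $X(t)\preceq X^*(t)$, and in either case this forces $X^*(t)\notin V_p$. Thus, given $\gamma>0$, there is $h\in(0,t)$ with the following property: for small $\eps$, outside an event of probability at most $\gamma$, the process $X^\eps$ is not modified during $[t-h,t]$. For every open set $W\subset\G$ it follows that
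\[
\pp(X^\eps(t)\in W)\le\gamma+\E\big[T(h)1_W(X^\eps(t-h))\big].
\]
As $T(h)1_W$ is continuous, the same inequality holds for $X^*$. Letting $W$ decrease to $\partial\G$ and then $\gamma\downarrow0$, we get $\pp(X^*(t)\in\partial\G)=0$. This holds for almost every $t$, so $X^*$ is a solution started at $p$.

\medskip

\noindent\textbf{Step 4.} Let $\phi(x):=\sum_i\arctan x_i^{(N)}$ and $t>0$. In the joint filtration of the limit processes,
\[
T(t-s)\phi(X^*(s))-T(t-s)\phi(X(s)),\quad0\le s\le t,
\]
is a bounded continuous martingale started at $0$. By Lemma \ref{mono} it is nonnegative at $t\wedge\sigma'$, so it vanishes at that time. On $\{\sigma'>t\}$ we thus have $\phi(X^*(t))=\phi(X(t))$ and $X(t)\preceq X^*(t)$, which gives $X^*(t)=X(t)$. The same argument applies to $\widetilde X$. Hence $X=\widetilde X$ on $[0,\sigma')$, and $p$ is good. This completes the proof of Theorem \ref{main}. \ep

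\end{document}
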